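\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\const}{\mathrm{const}}

\begin{document}

\title[Smooth non-analytic invariant tori]
{Smooth non-analytic invariant tori in every nowhere integrable
convex Hamiltonian system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Siegel disks with smooth boundary are known to occur in essentially all
non-degenerate families of holomorphic maps. We prove the corresponding
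theorem in Hamiltonian dynamics, in any number $n \geq 2$ of degrees of
freedom. In each neighborhood of a KAM torus, a real analytic convex
Hamiltonian is either analytically integrable on some open set, or has
uncountably many quasi-periodic invariant tori which are $C^\infty$ and
nowhere analytic. No genericity is assumed. It follows that the planar
circular restricted three-body problem has such tori for all but countably
many small mass ratios.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{A}, Avila isolated the mechanism behind the smooth Siegel disks of
P\'erez-Marco and of Buff and Ch\'eritat (see also \cite{ABC1}). The size of
the linearization domain is upper semicontinuous, and it can be lowered at
will by a small change of rotation number. He hoped that this mechanism would
work far beyond quadratic polynomials. In one complex variable it does: Avila,
Buff and Ch\'eritat \cite{ABC2} found smooth Siegel disks in every Lipschitz
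family parametrized by the rotation number in which non-linearizable maps are
dense. The one special input of \cite{A}, the optimality of the Brjuno
condition, has itself recently been extended to all polynomials \cite{DLZ} and
rational maps \cite{G}.

Here we treat the problem in which small divisors first appeared, the
quasi-periodic motions of an analytic Hamiltonian system. The tori provided by
KAM theory are analytic. We show that {\it unless a convex analytic
Hamiltonian is integrable on some open set, each of its KAM tori is a limit of
quasi-periodic tori which are $C^\infty$ and nowhere analytic}. The tori can
be taken quasianalytic. Alternatively, one can prescribe the exact width of the
complex strip on which the motion is linearized, with smooth boundary values.

The Hamiltonian is given, and is never perturbed. This is the difference with
Herman's study of Liouville tori of generic smooth systems \cite{He2}, and with
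the recent constructions of $C^\infty$ twist maps having non-differentiable or
Denjoy invariant circles \cite{W}, \cite{J}. Whether such circles exist for
analytic twist maps is a different question, which we do not settle.

Uniformization, renormalization and the Intermediate Value Theorem, on which
\cite{A} and \cite{ABC2} rest, are not available here. Moreover, a torus can be
analytic even though its linearizing map is not. We keep from \cite{A} only the
final limiting argument. The main step is a Newton scheme which either
converges to analytic action-angle variables, or stops at a simple resonance
that dominates the quadratic errors. Nothing is known about the shape of the
resonant potential, but the Wiman--Valiron method \cite{Ha} finds a complex
region where it looks like that of a pendulum. The square root in the equation
of the pendulum then forces nearby KAM tori to branch.

Several ingredients are classical. Dividing by a small divisor on whose zero
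set the numerator almost vanishes is in the spirit of Ito \cite{I}. The
averaging near a simple resonance follows \cite{Pos}, \cite{BiC}, and
Lemma~\ref{riccati} is a form of the Birkhoff--Herman estimate \cite{He1}.

In the last subsection we verify the hypothesis for nearly integrable systems
satisfying Poincar\'e's condition \cite{Poi}, including the restricted
three-body problem. For this we adapt an argument of Arnaud, Massetti and
Sorrentino \cite{AMS} (see also \cite{FS}).

\section{Main result}

\subsection{Invariant tori}

Let $n \geq 2$, $\T^n=\R^n/2\pi\Z^n$ and
$\T_s=\{x \in \C^n/2\pi\Z^n,\ \max_i |\im x_i|<s\}$, with the convention
$\overline \T_0=\T^n$. We write $|k|=\sum |k_i|$ for $k \in \Z^n$,
$\|\cdot\|$ for the Euclidean norm, and $B_R$ for the complex Euclidean ball of
radius $R$ around $0$.

Let $H(x,y)$ be real analytic on an open set $W \subset \T^n \times \R^n$, and
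fix a complex neighborhood $W_\C$ on which it is holomorphic. The vector field
$X_H$ is $\dot x=H_y$, $\dot y=-H_x$. We assume that $H$ is {\it convex}, that
is, $H_{yy}$ is positive definite on $W$.

An {\it invariant embedding} with frequency $\omega \in \R^n$ is a $C^1$ map
$K:\T^n \to W$,
\[
K(\theta)=(\theta+u(\theta),v(\theta)), \qquad DK\,\omega=X_H \circ K,
\]
whose first component is a diffeomorphism. Its image is a graph $y=w(x)$ on
which the flow is conjugate to a linear flow, and $\omega$ is the mean of
$H_y \circ K$. If $\omega$ is non-resonant the graph is Lagrangian, since the
pullback of the symplectic form is constant and has zero mean. If $K$ is
analytic and $\omega$ is Diophantine, we speak of a {\it KAM embedding} and a
{\it KAM torus}.

We say that $H$ is {\it integrable near} a KAM torus if there are a real ball
$B$ and an analytic symplectic embedding $\Phi:\T^n \times B \to W$ such that
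$H \circ \Phi=N(y)$, $\det D^2N \neq 0$, and the maps $\Phi(\cdot,y)$ are
invariant embeddings, one of which parametrizes the given torus. If this
happens for no KAM torus in $W$, we say that $H$ is {\it nowhere integrable}.

\begin{thm} \label{main}
Let $H$ be real analytic, convex and nowhere integrable. Then every $C^\infty$
neighborhood of a KAM torus contains uncountably many invariant Lagrangian tori
which are $C^\infty$ and nowhere analytic, and on which the flow is $C^\infty$
conjugate to a minimal linear flow.
\end{thm}

Since $W$ may be shrunk, this is the alternative stated in the abstract. We
shall prove a more precise result. Call $0<s \leq 1$ {\it admissible} for a
KAM embedding $K$ if $K$ extends holomorphically to a neighborhood of
$\overline \T_s$, with values in $W_\C$ and with injective first component.

For $r \geq 0$, let $E_r$ be a Fr\'echet space of maps
$\overline \T_r \to \C^{2n}$, continuously included in $C^1$. We assume that
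for every $s>r$ the holomorphic maps on $\T_s$ restrict continuously into
$E_r$, and we identify $K$ with $(u,v)$. As in \cite{A}, one can take for $E_r$
the space of $C^\infty$ maps, or a quasianalytic class such as the one given by
bounds $C(j \log j)^j$ on the derivatives of order $j \geq 2$.

\begin{thm} \label{precise}
Let $H$ be as in Theorem~\ref{main}, let $K_0$ be a KAM embedding, and let
$r \geq 0$ be smaller than some admissible width of $K_0$. Every neighborhood
of $K_0$ in $E_r$ contains invariant embeddings, with non-resonant frequencies
and uncountably many distinct images, which are holomorphic on $\T_r$ (if
$r>0$) and extend holomorphically to no $\T_s$ with $s>r$. If $r=0$, their
images can be taken nowhere analytic.
\end{thm}

Theorem~\ref{main} is the case $r=0$, $E_0=C^\infty$. The proof uses two
properties. The first is the semicontinuity of the width of analyticity.

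\smallskip
(P1)\, For $m \geq 1$, let $\mathcal F_m$ be the set of invariant embeddings
for which $(u,v)$ has a holomorphic extension to $\T_{r+1/m}$ bounded by $m$.
Let $\mathcal G_m$ be the set of those whose image is the graph of a function
having a holomorphic extension to $\T_{1/m}$ bounded by $m$. By Montel's
Theorem, both sets are $C^1$ closed among invariant embeddings.

\smallskip
(P2)\, The width can be lowered by an arbitrarily small change of torus, in a
way which no reparametrization repairs. This is the content of the next
proposition, proved in \S\S\ref{res}--\ref{branch}.

\begin{prop} \label{drop}
Let $K$ be a KAM embedding near whose image $H$ is not integrable, let $s'$ be
admissible and let $0<s''<s'$. There are KAM embeddings $K_i$, converging to
$K$ uniformly on $\T_{s''}$, with the following property. Along no subsequence
do there exist holomorphic maps $G_i$ on $\T_{s'}$ which converge uniformly to
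$K$ and satisfy $G_i(\T^n) \subset K_i(\T^n)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{precise}]
Let $U$ be an open neighborhood of $K_0$ in $E_r$ whose closure lies in the
given one. Let $\mathcal K$ be the set of KAM embeddings in $U$ which are
holomorphic near $\overline \T_r$, and let $X$ be the closure of $\mathcal K$.
If $U$ is small, each element of $\mathcal K$ has an admissible width larger
than $r$, and $X$ is a complete metric space of invariant embeddings,
holomorphic on $\T_r$ if $r>0$. We check that the following closed sets are
nowhere dense in $X$.

{\it The sets $\mathcal F_m$.} Given $K \in \mathcal K$, apply
Proposition~\ref{drop} with $r<s''<s'<r+1/m$. Then $K_i \to K$ in $E_r$, so
$K_i \in \mathcal K$ for large $i$. If a subsequence lay in $\mathcal F_m$, it
would converge on $\T_{s'}$ by Vitali's Theorem, and we could take $G_i=K_i$.

{\it The sets $\mathcal G_m$, if $r=0$.} Take $s'$ so small that
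$\theta+u(\theta) \in \T_{1/(2m)}$ on $\T_{s'}$. If a subsequence of the $K_i$
lay in $\mathcal G_m$, with graphs $w_i$, we could take
$G_i(\theta)=(\theta+u(\theta),w_i(\theta+u(\theta)))$.

{\it The set of embeddings with a given image.} If infinitely many $K_i$ had
the same image as $K$, we could take $G_i=K$.

{\it The sets $\{k \cdot \omega=0\}$, $k \neq 0$.} These do not meet
$\mathcal K$.

By Baire's Theorem, the elements of $X$ which avoid the sets of the first,
second and fourth kinds have uncountably many distinct images. When $r=0$, such
an image is not an analytic submanifold, since it would then be an analytic
graph. The set of points near which it is analytic is open and invariant, so it
is empty by minimality.
\end{proof}

\begin{rem}
Convexity cannot be replaced by $\det H_{yy} \neq 0$ in Theorem~\ref{main}.
Let $H=y_1y_3+y_2y_4+V(x_1,x_2)$, with all Fourier coefficients of $V$
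non-zero. No invariant embedding has a rational frequency, so $H$ is nowhere
integrable, and there are KAM tori of every Diophantine frequency. For an
invariant embedding with non-resonant frequency, $u_1,u_2,v_3,v_4$ are constant
and $v_1,v_2$ depend only on $\theta_1,\theta_2$. The equations of motion give
$|\hat v_j(k)|^2=|k_j \hat V(k)|\,|\hat u_{j+2}(k)|$ for $j=1,2$ and
$k \neq 0$. So the torus is always analytic.
\end{rem}

\subsection{Resonances} \label{res}

We begin with two elementary estimates.

\begin{lemma} \label{riccati}
Let $y=w(x)$ be an invariant $C^2$ Lagrangian graph along which $H_{yy} \geq c$
and $\|H_{xx}\|,\|H_{xy}\| \leq \epsilon \leq 1$. Then
$\|Dw\| \leq C\sqrt\epsilon$, where $C$ depends only on $c$.
\end{lemma}

\begin{proof}
The function $H(x,w(x))$ is constant. Differentiating twice, the symmetric
matrix $U=Dw$ satisfies
\[
(H_y \cdot \partial_x)U+UH_{yy}U+H_{xy}U+UH_{yx}+H_{xx}=0.
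\]
Choose $x$ and a unit vector $e$ for which $\kappa=e \cdot U(x)e$ is maximal or
minimal. Then $Ue=\kappa e$ and $e \cdot (H_y \cdot \partial_x)Ue=0$, so
$c\kappa^2 \leq \epsilon(1+2|\kappa|)$.
\end{proof}

\begin{lemma} \label{two}
Let $F$ be holomorphic on $B_R$, $R \leq 1$, with $|F| \leq 1$, and with
$|F| \leq a \leq 1$ at real points. If $\|p\| \leq R-\sigma$ then
\[
|F(p)| \leq \min\{a^{c\sigma},\ a^{1-C\|\im p\|/\sigma}\},
\]
where $c,C>0$ are universal.
\end{lemma}

\begin{proof}
The complex line through $\re p$ with direction $\im p$ meets $B_R$ in a disk,
one of whose diameters consists of real points. The point $p$ is at distance at
least $\sigma$ from the boundary circle. In the upper half of the unit disk,
the harmonic measure of the diameter seen from $z$ is
$\frac 2 \pi \arctan \frac {1-|z|^2} {2 \im z}$. Apply the two constants
theorem.
\end{proof}

We shall also use the three lines theorem: if $F$ is holomorphic on $\T_s$, the
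logarithm of $\sup_{\overline \T_t}|F|$ is a convex function of $t \in [0,s)$.

\smallskip
We now prepare the proof of Proposition~\ref{drop}. Fix
\[
s''<s_-<s_0<s_+<s', \qquad m \in \Z, \quad m \geq 2s_0/(s_+-s_0).
\]
The symplectic map $(x,y) \mapsto (x+u(x),v(x)+(\mathrm{Id}+Du(x))^{-T}y)$
turns $K$ into the zero section and preserves convexity. The frequency
$\omega_0$ of $K$ is Diophantine. So finitely many steps of the Birkhoff normal
form, which fix the zero section pointwise and lose arbitrarily little width,
give
\[
H=\const+\omega_0 \cdot y+\tfrac 1 2 Ay \cdot y+N_3(y)+O(\|y\|^{m+3})
\]
near $\overline \T_{s_+} \times \{0\}$. Here $A$ is positive definite and
$N_3=O(\|y\|^3)$ is a polynomial. If maps $G_i$ as in Proposition~\ref{drop}
existed, then inverting their first components would show that the tori are
graphs of functions tending to $0$ on $\T_{s_+}$. So it is enough to prove the
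following statement, in these coordinates.

\smallskip
$(*)$\, {\it For every small $\delta>0$ there is a KAM embedding,
$2\delta$-close to the zero section on $\T_{s''}$, whose image is not the graph
of a function holomorphic on $\T_{s_+}$ and bounded by $1$.}
\smallskip

Replace $y$ by $\eta y$ and $H$ by $H/\eta^2$, with $\eta>0$ small. This only
rescales time. Dropping the constant, we get
\begin{equation} \label{stage}
H=N(y)+f(x,y), \qquad N(y)=\omega \cdot y+h(y), \qquad \omega=\omega_0/\eta,
\end{equation}
where $h=\frac 1 2 Ay \cdot y+O(\eta)$ and $|f| \leq \eta^m$, for
$x \in \T_{s_+}$ and $y$ in any fixed ball. From now on $C,c>0$ denote
constants independent of $\eta$ and $\delta$, and $o(\cdot)$ refers to
$\eta \to 0$ with $\delta$ fixed.

The next lemma is the only place where non-integrability is used.

\begin{lemma} \label{nf}
For every small $\eta$ there are $\rho=e^{-\lambda} \leq \eta^m$, a width
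$s_1=s_0-o(1)$, a primitive $k_0 \in \Z^n$ with $|k_0| \to \infty$, and a real
holomorphic symplectic embedding
\[
\Psi:\T_{s_1} \times \{\|z\|<\lambda^{-C}\} \to \T_{s_0} \times B_C,
\]
$o(1)$-close in $C^1$ to a translation $(x,z) \mapsto (x,y_*+z)$, such that,
with $\xi=k_0 \cdot x/|k_0|$,
\begin{equation} \label{normal}
H \circ \Psi=\const+\omega_* \cdot z+\tfrac 1 2 A_*z \cdot z
+V(\xi)+S(\xi,z)+F(x,z).
\end{equation}
Here $k_0 \cdot \omega_*=0$, $\|\omega_*\| \leq C/\rho$, $A_*=A+o(1)$, and
\[
|V| \leq 6\rho, \qquad |S| \leq \lambda^C(\|z\|^3+\rho\|z\|), \qquad
|F| \leq e^{-\lambda^2}.
\]
Moreover $V=\sum V_je^{ij\xi}$, where $j$ runs over the non-zero multiples of
$|k_0|$, and
\begin{equation} \label{big}
|V_j|e^{js_1} \geq \rho^{5/4}/4 \quad \text{for some }
0<j \leq \lambda^{5/4}.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: the iteration.} A {\it stage} $(s,R,\rho)$ is a system of real
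holomorphic symplectic coordinates on a domain $\T_s \times D$, in which $H$
has the form (\ref{stage}) and:
\begin{itemize}
\item $p=\nabla h(y)$ maps $D$ biholomorphically onto $B_R$ and is
$C^1$ close to $Ay$;
\item $|f| \leq 1$, and $|f| \leq \rho$ when $y$ is real.
\end{itemize}
We start from the stage $(s_0,1,\eta^m)$. At any stage put
$\lambda=\log(1/\rho)$ and $\sigma=\lambda^{-1/8}$, and regard functions of $y$
as functions of $p$. Let $D(R')=\{\|p\|<R'\}$, and let $D^\flat(R')$ be its
part where $\|\im p\|<\lambda^{-2}$. Lemma~\ref{two} gives
\[
|f| \leq \hat\rho:=\exp(-c\lambda^{7/8}) \quad \text{on }
\T_s \times D(R-\sigma).
\]
It also gives the following principle.

\smallskip
$(\flat)$\, A holomorphic function bounded by $1$ on $D(R')$, and by
$b \geq \rho$ at real points, is bounded by $2b$ on $D^\flat(R'-\sigma/2)$.
\smallskip

Write $f=\sum f_k(p)e^{ik \cdot x}$. Call the stage {\it resonant} if there are
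$k$ with $0<|k| \leq \lambda^{5/4}$ and a real $p \in B_{R-\sigma}$ such that
\begin{equation} \label{resonant}
k \cdot (\omega+p)=0, \qquad |f_k(p)|e^{|k|s}>\rho^{5/4}.
\end{equation}

Suppose that the stage is not resonant, and let $0<|k| \leq \lambda^{5/4}$. If
the hyperplane $k \cdot (\omega+p)=0$ misses $B_{R-\sigma}$, put $g_k=0$.
Otherwise put $g_k=f_k \circ \pi_k$, where $\pi_k=\pi_{-k}$ is a holomorphic
retraction of $B_{R-\sigma}$ onto its intersection with the hyperplane, taking
real points to real points. For the unit ball and the hyperplane $p_1=d$, such
a retraction is
\[
(p_1,p') \mapsto \Big(d,\ \frac {1-d^2} {1-dp_1}\,p'\Big).
\]
Then $|g_k|e^{|k|s}$ is at most $\hat\rho$, and at most $\rho^{5/4}$ at real
points. Summing over $0<|k| \leq \lambda^{5/4}$, define the real holomorphic
functions
\[
g=\sum g_ke^{ik \cdot x}, \qquad
\chi=\sum \frac {f_k-g_k} {ik \cdot (\omega+p)}\,e^{ik \cdot x}.
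\]

By the maximum principle, the $k$-th quotient at $p$ is at most $t^{-1}$ times
the supremum of $|f_k-g_k|$ on the complex disk of radius $2t$ around $p$ in
the direction $k$. Take $t=\lambda^{-2}/4$ and use $(\flat)$, first for
$(f_k-g_k)e^{|k|s}$ and then for $\chi$. We find that $f$, $\chi$ and
\[
\{N,\chi\}=-(\omega+p) \cdot \chi_x=-\sum (f_k-g_k)e^{ik \cdot x}
\]
are bounded by $\lambda^C\hat\rho$ on $\T_s \times D(R-2\sigma)$, and by
$\lambda^C\rho$ on $\T_s \times D^\flat(R-4\sigma)$.

By the Cauchy estimates, the flow $\Phi^t$ of $\chi$ is defined on
$\T_{s-\sigma} \times D(R-5\sigma)$ for $0 \leq t \leq 1$. It is
$\lambda^C\hat\rho$-close to the identity in $C^1$, and it moves points with
real $y$ by at most $\lambda^C\rho$. Taylor's formula gives
$H \circ \Phi^1=N+f_0+f^+$, where
\begin{equation} \label{taylor}
f^+=g+\sum_{|k|>\lambda^{5/4}} f_ke^{ik \cdot x}
+\int_0^1 \big\{f+(1-t)\{N,\chi\},\chi\big\} \circ \Phi^t\,dt.
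\end{equation}
Thus $|f^+| \leq \lambda^C\hat\rho \leq 1$, and for real $y$
\[
|f^+| \leq \lambda^C\big(\rho^{5/4}+e^{-\lambda^{9/8}}+\rho^2\big)
\leq \rho^{9/8}.
\]
In the variable $p$, the map $\nabla(h+f_0)$ is $\lambda^C\hat\rho$-close to
the identity in $C^1$. So it takes a subdomain of $D(R-5\sigma)$
biholomorphically onto $B_{R-6\sigma}$. We have obtained a stage
$(s-\sigma,R-6\sigma,\rho^{9/8})$. The size of $\omega$ entered none of these
estimates.

Since $\lambda$ grows geometrically, the sums of $\sigma$ and of
$\lambda^C\hat\rho$ over all stages are $o(1)$. Hence, uniformly in the stage,
$s=s_0-o(1)$, $R=1-o(1)$, $\nabla h=Ay+o(1)$ in $C^1$, the domain $D$ contains
$\{\|Ay\|<1/2\}$, and the total change of coordinates is $o(1)$-close to the
identity in $C^1$.

If no stage were resonant, the changes of coordinates would converge on
$\T_{s_-} \times \{\|Ay\|<1/2\}$ to a symplectic embedding $\Phi$ close to the
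identity, with $H \circ \Phi=N_\infty(y)$ and $D^2N_\infty=A+o(1)$. Its image
would contain the zero section, on which the first integral
$y \circ \Phi^{-1}$ is constant by minimality. So $H$ would be integrable near
the image of $K$. Therefore some stage $(s,R,\rho)$ is resonant. We fix it,
together with $k$ and $p$ as in (\ref{resonant}).

\smallskip
{\it Step 2: choice of a simple resonance.} Let $k_0$ be primitive and parallel
to $k$. Since $|k_0 \cdot \omega_0| \leq \eta\|k_0\|$, we have
$|k_0| \to \infty$. Consider $\phi=f_ke^{|k|s}$ on the hyperplane
$\Pi=\{k \cdot (\omega+p)=0\}$, and note that $|\phi| \leq 1$.

If $|\phi|>2|\phi(p)|$ at some real point of $\Pi$ within $\lambda^{-2}$ of
$p$, move $p$ there, and repeat. This stops after at most $2\lambda$ moves, so
the total displacement is $o(\sigma)$. At the final point,
$a=|\phi(p)| \geq \rho^{5/4}$, and $|\phi| \leq 2a$ on the real ball of radius
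$\lambda^{-2}$ in $\Pi$. By Lemma~\ref{two}, $|\phi| \leq Ca$ on the complex
ball of radius $\lambda^{-3}$ in $\Pi$. By the Cauchy estimates,
$|\phi| \geq a/2$ on the ball of radius $\lambda^{-4}$.

If $l \in \Z^n \setminus \Z k_0$, the component of $l$ orthogonal to $k_0$ has
length at least $1/\|k_0\| \geq \lambda^{-5/4}$. Comparing volumes, we find a
real point $p_*=\nabla h(y_*)$ in the last ball such that
\[
|l \cdot (\omega+p_*)| \geq \lambda^{-C} \quad \text{for all }
l \in \Z^n \setminus \Z k_0 \text{ with } |l| \leq \lambda^5.
\]
After increasing $C$, these bounds hold on the complex ball of radius
$\lambda^{-C}$ around $y_*$. On this ball $|f| \leq 2\rho$, by $(\flat)$.

\smallskip
{\it Step 3: averaging.} We work on this ball, and denote by a bar the average
over the subtorus $k_0 \cdot x=0$. Suppose that $H=N+g+F$, with $g=\overline g$
and $|g| \leq 3\rho$. Initially $g=0$ and $F=f$. Choose $\chi$ so that
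$-\{N,\chi\}$ is the part of $F-\overline F$ with frequencies
$|l| \leq \lambda^5$. Then $|\chi| \leq \lambda^C\sup|F|$. Apply the time one
map of $\chi$, giving up $\lambda^{-3}$ in width and a fraction $\lambda^{-2}$
of the radius.

This replaces $g$ by $g+\overline F$. As in (\ref{taylor}), it replaces $F$ by
the high frequency part of $F-\overline F$ plus
$\int_0^1 \{g+F+(1-t)\{N,\chi\},\chi\} \circ \Phi^t dt$. The new $F$ is
bounded by
\[
\lambda^C(e^{-\lambda^2}+\rho)\sup|F| \leq \rho^{3/4}\sup|F|.
\]
After $\lceil 2\lambda \rceil$ steps, we reach a width
$s_1 \geq s-3\lambda^{-2}$ on which $|F| \leq e^{-\lambda^2}$. Throughout,
$|g-\overline f| \leq 4\rho^{7/4}$, so indeed $|g| \leq 3\rho$. Finally,
\[
|g_k(y_*)|e^{|k|s_1} \geq \tfrac 1 2 \rho^{5/4}e^{-3\lambda^{-3/4}}
-4\rho^{7/4} \geq \rho^{5/4}/4.
\]
Put $z=y-y_*$, $\omega_*=\omega+p_*$ and $A_*=D^2h(y_*)$, and let $V$ be
$g(\cdot,y_*)$ minus its mean. The bound on $S$ follows from Taylor's formula
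and the Cauchy estimates, and $\|\omega_*\| \leq C/\eta \leq C/\rho$.
\end{proof}

\subsection{Branch points} \label{branch}

The potential $V$ may have many harmonics of comparable size. Nevertheless, it
behaves like a single harmonic somewhere near the edge of its strip.

\begin{lemma} \label{wv}
There are $\nu \in [|k_0|,\lambda^{3/2}]$, $\beta \in [\rho^{3/2},7\rho]$ and
$\xi_1 \in \C$ with $\im \xi_1=s_1-d$, where $d=\frac 2 3 \nu^{-1/3}$, such
that
\[
V(\xi_1+\tau/\nu)=\beta(e^{-i\tau}+o(1)) \ \text{ for } |\tau| \leq 1, \qquad
V(\xi)=o(\beta) \ \text{ for } |\im \xi|<s_-.
\]
\end{lemma}

\begin{proof}
Let $\nu>0$ maximize $|V_j|\exp(js_1-j^{2/3})$. By (\ref{big}), the maximum is
at least $\rho^{5/4}\exp(-\lambda^{5/6})/4 \geq \rho^{3/2}$. Since
$|V_\nu|e^{\nu s_1} \leq 6\rho$, we get $\nu \leq \lambda^{3/2}$. Put $t=s_1-d$
and $a=|V_\nu|e^{\nu t} \geq \rho^{3/2}$. For $j=b\nu>0$, maximality gives
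\[
|V_{\pm j}|e^{jt} \leq
a\exp\big(\nu^{2/3}(b^{2/3}-\tfrac 2 3 b-\tfrac 1 3)\big) \leq
a\exp\big(-c\nu^{2/3}\min\{|b-1|,|b-1|^2\}\big).
\]
In particular all these terms are at most $a$. Since
$|j| \geq |k_0| \to \infty$ and $t \to s_0>s_-$, we get $V=o(a)$ for
$|\im \xi|<s_-$.

Now let $|\im \xi-t| \leq 1/\nu$. The terms $V_je^{ij\xi}$ with $j>0$ add up to
$o(a)$. The terms $V_{-j}e^{-ij\xi}$ with $|b-1|>\nu^{-1/6}$ add up to at most
\[
a\sum \exp(b-c\nu^{1/2}|b-1|) \leq Ca\nu\exp(-c\nu^{1/3}/2)=o(a).
\]
Thus $V=P+o(a)$, where $P=\sum_{|j-\nu| \leq \nu^{5/6}} V_{-j}e^{-ij\xi}$. Let
$\beta=|P(\xi_0)|$ be the maximum of $|P|$ on the line $\im \xi=t$. Then
$a \leq \beta \leq 7\rho$. The trigonometric polynomial $e^{i\nu\xi}P$ has
degree at most $\nu^{5/6}$, so Bernstein's inequality gives
$P(\xi_0+\tau/\nu)=P(\xi_0)e^{-i\tau}+o(\beta)$ for bounded $\tau$. Take
$\xi_1=\xi_0+\nu^{-1}\arg P(\xi_0)$.
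\end{proof}

We use the analytic KAM Theorem in the following form.

\smallskip
(KAM)\, {\it Given $A$, $0<s''<s_- \leq 1$ and $\delta>0$, there are
$\gamma,\kappa>0$ such that the following holds for every
$\tilde\omega \in \R^n$. A real holomorphic Hamiltonian which is $\kappa$-close
to $\tilde\omega \cdot I+\frac 1 2 AI \cdot I$ on $\T_{s_-} \times B_1$ has a
KAM embedding $\delta$-close to the zero section on $\T_{s''}$, whose frequency
satisfies $|l \cdot \omega'| \geq \gamma|l|^{-n}$ for all $l \neq 0$.}
\smallskip

This is Theorem 1 of \cite{S}, applied after a small translation in $I$. The
constants there depend on the frequency only through its Diophantine constants.
For small $\gamma$, every ball of a given radius contains a vector $\omega'$ as
above, wherever its center is.

\begin{proof}[Proof of Proposition~\ref{drop}]
We prove $(*)$.

{\it Step 1: the torus.} Let $e$ be a real multiple of $k_0$ with
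$\frac 1 2 A_*e \cdot e=1$. Decompose $z=\zeta e+z^\perp$, where
$A_*e \cdot z^\perp=0$. Then
\begin{equation} \label{split}
\omega_* \cdot z+\tfrac 1 2 A_*z \cdot z=
\zeta^2+\omega_* \cdot z^\perp+\tfrac 1 2 A_*z^\perp \cdot z^\perp.
\end{equation}
Substitute $z=\sqrt\beta\,(e+I)$ in (\ref{normal}) and divide by $\beta$. On
$\T_{s_-} \times B_1$ we have $V=o(\beta)$, $F=o(\beta)$ and
$|S| \leq \lambda^C\rho^{1/4}\beta$. So (KAM) applies for small $\eta$. It gives
an invariant graph $\Lambda$ of $H \circ \Psi$, with frequency
$\sqrt\beta\,\omega'$, on which
\begin{equation} \label{size}
\zeta=\sqrt\beta\,(1+O(\delta)), \qquad z^\perp=O(\delta\sqrt\beta).
\end{equation}

The $x$-gradients of $V$ and $S$ are parallel to $e$. So along the
parametrization of $\Lambda$ we have
$\sqrt\beta\,\omega' \cdot \partial_\theta z^\perp=O(e^{-\lambda^2})$ on
$\T_{s''}$. Solving in Fourier series, we find a constant $z_0^\perp$ such
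that, for small $\eta$,
\begin{equation} \label{perp}
\|z^\perp-z_0^\perp\| \leq e^{-\lambda^2/2} \quad \text{on } \Lambda.
\end{equation}

Composing with $\Psi$ and undoing the scaling by $\eta$, we get a KAM embedding
$2\delta$-close to the zero section on $\T_{s''}$. Suppose that its image is a
graph as in $(*)$. In the coordinates (\ref{stage}), this means that
$\Psi(\Lambda)$ is the graph of a function $w$ which is holomorphic on
$\T_{s_+}$ and bounded by $1/\eta$. We shall reach a contradiction.

\smallskip
{\it Step 2: the complex torus stays in the domain of the normal form.} On
$\T^n$ the function $w$ is bounded, and $\|Dw\| \leq C\eta^{m/2}$ by
Lemma~\ref{riccati}. Apply the three lines theorem to $w-w(0)$. By the choice
of $m$, we get $\|w\| \leq C$ on $\T_{s_0}$.

Let $X(x)$ be the first component of $\Psi(x,0)$, and let
$\Gamma(x)=(X(x),w(X(x)))$. The difference $\Gamma-\Psi(\cdot,0)$ is bounded by
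$C$ on $\T_{s_1}$, and by $C\sqrt\rho$ on $\T^n$ because of (\ref{size}). Since
$d \geq \frac 2 3 \lambda^{-1/2}$, the three lines theorem bounds it by
$C\rho^{d/4} \leq Ce^{-\sqrt\lambda/6}$ on $\T_{s_1-d/2}$. This is smaller than
any power of $1/\lambda$, and $\Psi$ is $C^1$ close to a translation. So
$(\tilde x,\tilde z)=\Psi^{-1} \circ \Gamma$ is well defined and holomorphic on
$\T_{s_1-d/2}$, and
\begin{equation} \label{close}
\|\tilde x(x)-x\|+\|\tilde z(x)\| \leq Ce^{-\sqrt\lambda/6}.
\end{equation}
This map takes $\T^n$ into $\Lambda$, so
$H \circ \Psi(\tilde x,\tilde z)$ is constant.

\smallskip
{\it Step 3: reduction to a pendulum.} By (\ref{perp}), (\ref{close}) and the
three lines theorem,
\[
\|\tilde z^\perp-z_0^\perp\| \leq e^{-\lambda^2d/8} \leq \rho^4 \quad
\text{on } \T_{s_1-3d/4}.
\]
As $\|\omega_*\| \leq C/\rho$, the last two terms of (\ref{split}) are constant
on this strip up to $o(\beta)$. By (\ref{close}) and
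$\rho \leq \rho^{1/4}\sqrt\beta$, we also have
\[
S(\tilde\xi,\tilde z)=o(\|\tilde z\|^2+\beta)=o(|\tilde\zeta|^2+\beta).
\]
Evaluating the energy at a real point by means of (\ref{size}), we obtain
\begin{equation} \label{pend}
\tilde\zeta^2+V(\tilde\xi)=\beta(1+O(\delta))+o(|\tilde\zeta|^2+\beta) \quad
\text{on } \T_{s_1-3d/4}.
\end{equation}

\smallskip
{\it Step 4: the square root.} Let $\varsigma \in \{0,\pm1\}^n$ be the vector
of signs of the entries of $k_0$, and consider the loop
\[
x(\tau)=(\xi_1+\tau/\nu)\,\varsigma, \qquad |\tau|=1/2.
\]
It lies in $\T_{s_1-3d/4}$, because $\nu d \to \infty$. By (\ref{close}) and
$\nu \leq \lambda^{3/2}$, we have $\tilde\xi=\xi_1+(\tau+o(1))/\nu$ along it.
Lemma~\ref{wv} and (\ref{pend}) give first $\tilde\zeta^2=O(\beta)$, and then
\[
\tilde\zeta(x(\tau))^2/\beta=1-e^{-i\tau}+O(\delta)+o(1).
\]
For small $\delta$ and $\eta$, the right side does not vanish and winds once
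around $0$. The left side is the square of a continuous function on the loop,
so its winding number is even. This is the desired contradiction.
\end{proof}

\subsection{The restricted three-body problem}

Let $\Omega \subset \R^n$ be open, and let
$H_\epsilon=H_0(y)+\epsilon H_1(x,y,\epsilon)$ be real analytic near
$\T^n \times \Omega \times \{0\}$, with $D^2H_0$ positive definite. The
{\it Poincar\'e set} consists of the $y \in \Omega$ for which there is
$k \neq 0$ such that $k \cdot \nabla H_0(y)=0$ and the $k$-th Fourier
coefficient of $H_1(\cdot,y,0)$ is not zero. For instance, it is dense for
\[
H_\epsilon=\tfrac 1 2 \|y\|^2+\epsilon\prod_{j=1}^n (2-\cos x_j)^{-1}.
\]

\begin{thm} \label{family}
Assume that the Poincar\'e set is dense, and let $B \Subset \Omega$ be a ball.
There is $\epsilon_0>0$ such that, for all but countably many
$|\epsilon|<\epsilon_0$, the Hamiltonian $H_\epsilon$ has uncountably many
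$C^\infty$ nowhere analytic quasi-periodic invariant tori in $\T^n \times B$.
They accumulate on every KAM torus in $\T^n \times B$.
\end{thm}

\begin{proof}
For small $\epsilon$, $H_\epsilon$ is convex and has KAM tori in
$W=\T^n \times B$. By Theorem~\ref{main}, it remains to show that it is nowhere
integrable outside a countable set of $\epsilon$. We follow the method of
\cite{AMS}.

Take balls $B \Subset B' \Subset B'' \Subset \Omega$. By Lemma~\ref{riccati},
an analytic invariant Lagrangian graph $w$ in $\T^n \times B''$ has
$\|Dw\| \leq C\sqrt{|\epsilon|}$. So the mean velocity of any of its orbits is
within $C\sqrt{|\epsilon|}$ of $\nabla H_0(w(x))$, for every $x$.

Let $\mathcal P$ be the set of points $y_* \in B'$ of the Poincar\'e set for
which $\omega=\nabla H_0(y_*) \in \Q^n$. It is countable, and it is dense in
$B'$ because rational vectors are dense in each hyperplane $k^\perp$. Fix
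$y_* \in \mathcal P$ and $T>0$ with $T\omega \in 2\pi\Z^n$. Let $Z(y_*)$ be the
set of $|\epsilon|<\epsilon_0$ for which there is an analytic invariant
Lagrangian graph in $\T^n \times B''$ on which the lifted time $T$ map is
$(x,y) \mapsto (x+T\omega,y)$. Such a graph is $C\sqrt{|\epsilon|}$-close to
$y=y_*$.

We claim that an accumulation point
$\epsilon_* \in (-\epsilon_0,\epsilon_0)$ of $Z(y_*)$ is an interior point.
Let $\epsilon_j \to \epsilon_*$ be distinct points of $Z(y_*)$. Passing to a
subsequence, the corresponding graphs $w_j$ converge uniformly to some $w_*$.
Along an orbit in the graph of $w_j$, let $(\delta x,\delta y)$ solve the
linearized equations with $\delta x(0)=0$. Put $\psi=\delta y-Dw_j\,\delta x$
and $M=H_{yx}+H_{yy}Dw_j$. Then
\[
\delta\dot x=M\delta x+H_{yy}\psi, \qquad \dot\psi=-M^T\psi, \qquad
\delta x(T) \cdot \psi(T)=\int_0^T H_{yy}\psi \cdot \psi\,dt.
\]
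Hence $\|\delta x(T)\| \geq c_T\|\delta y(0)\|$, uniformly in $j$, and
$\partial x(T)/\partial y(0)$ is invertible along the graph of $w_*$.

By the Implicit Function Theorem, the equation $x(T)=x(0)+T\omega$ has a unique
solution $y(0)=w(x(0),\epsilon)$ near $w_*$, for $\epsilon$ near $\epsilon_*$.
It is analytic, and $w(\cdot,\epsilon_j)=w_j$ for large $j$. The conditions
that $y(T)=y(0)$, that $w \cdot dx$ is closed, and that $H_\epsilon$ is
constant on the graph are analytic identities. They hold for the $\epsilon_j$,
hence for all $\epsilon$ near $\epsilon_*$. A Lagrangian graph in an energy
level is invariant, so the claim follows.

The accumulation points of $Z(y_*)$ therefore form an open and closed subset of
$(-\epsilon_0,\epsilon_0)$. If it were not empty, it would contain $0$.
Dividing $y(T)-y(0)=0$ by $\epsilon$ and letting $\epsilon \to 0$, we would get
\[
\int_0^T \partial_xH_1(x+t\omega,y_*,0)\,dt=0 \quad \text{for all } x,
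\]
contradicting $y_* \in \mathcal P$. So $Z(y_*)$ is countable.

Finally, if $H_\epsilon$ is integrable near a KAM torus in $W$, the frequencies
of the neighboring tori fill an open subset of $\nabla H_0(B')$. Then
$\epsilon \in Z(y_*)$ for some $y_* \in \mathcal P$.
\end{proof}

Consider the planar circular restricted three-body problem with mass ratio
$\mu$, in rotating coordinates centered at the larger primary. Let $q$ be the
position of the massless body and $q_J=(1,0)$ that of the smaller primary. In
the Delaunay variables $(\ell,g,L,G)$ the Hamiltonian is $H_0+\mu H_1$, where
\[
H_0=-\frac 1 {2L^2}-G, \qquad
H_1=\frac 1 {\|q\|}+q \cdot q_J-\frac 1 {\|q-q_J\|}.
\]
The Kepler ellipse has semi-major axis $a=L^2$ and eccentricity
$\mathsf e=\sqrt{1-G^2/L^2}$. Let $\Omega$ be the set of $L>G>0$ with $a>1/2$
and $\mathsf e<\mathsf e_*(a):=|1-1/a|$. These ellipses do not meet the orbit
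of the smaller primary.

\begin{cor}
Let $B \Subset \Omega$ be a ball. For all but countably many small $\mu>0$, the
planar circular restricted three-body problem has uncountably many $C^\infty$
nowhere analytic quasi-periodic invariant tori in $\T^2 \times B$.
\end{cor}

\begin{proof}
Passing to $\exp(-H_0-\mu H_1)$ changes time by a constant factor on each
energy level. It does not change the Poincar\'e set, and $e^{-H_0}$ has the
positive definite Hessian
$e^{-H_0}\big(\nabla H_0\,\nabla H_0^T+\operatorname{diag}(3L^{-4},0)\big)$.
By Theorem~\ref{family}, we only need the density of the Poincar\'e set. This
goes back to \cite{Poi}, and here is a short proof.

Fix $L$ with $L^3 \in \Q$, $a>1/2$ and $a \neq 1$. The linear flow of frequency
$(L^{-3},-1)$ on $\T^2$ is periodic. Let $\overline H_1(\ell,g,\mathsf e)$ be
the average of $H_1$ along its orbits. If an interval of eccentricities avoided
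the Poincar\'e set, then by analyticity $\overline H_1$ would be independent of
$(\ell,g)$ for all $0<\mathsf e<\mathsf e_*$.

At $\mathsf e=\mathsf e_*<1$ the ellipse touches the unit circle, and $q=q_J$
at exactly one point of $\T^2$. Along the orbit through this point we have
$\|q(t)-q_J\| \leq C|t|$. By Fatou's Lemma, $\overline H_1 \to -\infty$ on this
orbit as $\mathsf e \to \mathsf e_*$. On every other orbit $\overline H_1$ has
a finite limit. This is a contradiction, and the values of $L$ considered are
dense.
\end{proof}

\end{document}
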